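\documentclass[12pt]{amsart}
\usepackage{amssymb}
\advance\textwidth30mm \advance\hoffset-15mm

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{probA}{Problem~A}
\newtheorem*{probB}{Problem~B}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}

\begin{document}

\title[Sharp transference theorems]
{Sign uncertainty and sharp transference theorems in dimensions 7, 8, and 24}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find best possible constants in the Euclidean transference theorems of the
geometry of numbers. For every lattice $L\subset\R^d$ and every $i=1,\dots,d$,
the successive minima of $L$ and of its dual satisfy
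\[
\lambda_i(L)\lambda_{d+1-i}(L^*)\le
\begin{cases}2,&d=8,\\ 4,&d=24,\end{cases}
\]
and for $d=7$ the covering radius satisfies $\mu(L)\lambda_1(L^*)\le 3/2$.
Up to similarity, the only extremizers are $\sE_8$, the Leech lattice, and
$\sE_7$, respectively.

These inequalities come from a sharp sign uncertainty principle in dimensions
$8$ and $24$ in which the sign is also prescribed on a hyperplane. The extremal
functions we construct are not radial. They combine the Fourier eigenfunctions
from sphere packing with eigenfunctions in dimensions $12$ and $28$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Transference problems}
Transference theorems, which go back to Khinchin and Mahler \cite{Ma39}, bound
the size of a lattice in terms of its dual. Let $L\subset\R^d$ be a lattice of
rank $d$ and let
\[
L^*=\{w\in\R^d\colon \langle w,v\rangle\in\Z\ \text{for all}\ v\in L\}.
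\]
The successive minimum $\lambda_i(L)$ is the least $r$ for which $L$ has $i$
linearly independent vectors of length at most $r$. The covering radius is
$\mu(L)=\max_{y\in\R^d}\operatorname{dist}(y,L)$. There are two basic extremal
problems.

\begin{probA}
For $1\le i\le d$, find
\[
\sup \lambda_i(L)\lambda_{d+1-i}(L^*)
\]
over all lattices $L\subset\R^d$.
\end{probA}

\begin{probB}
Find
\[
\sup \mu(L)\lambda_1(L^*)
\]
over all lattices $L\subset\R^d$.
\end{probB}

Lagarias, Lenstra, and Schnorr \cite{LLS90} obtained polynomial bounds in both
problems. Banaszczyk \cite{Ba93} applied Poisson summation to Gaussians and
proved the bounds $d$ in Problem~A and $d/2$ in Problem~B. These have the right
order of growth. For large $d$, Aggarwal and Stephens-Davidowitz \cite{AS19}
lowered the second one to $(0.1275+o(1))d$. The possibility of gaining from
optimized test functions is raised in \cite[Sec.~3.1]{MS18}.

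Yudin \cite{Yu96} used bandlimited test functions in Problem~B. His method gives
\begin{equation}\label{yudin}
\mu(L)\lambda_1(L^*)\le \pi^{-1}q_{d/2-1,1},
\end{equation}
where $q_{\alpha,1}$ is the first positive zero of the Bessel function
$J_\alpha$. The solution of the multivariate Logan problem shows that no other
positive definite bandlimited function does better in his argument; see
Gorbachev, Ivanov, and Tikhonov \cite[Theorem~1.1 and Sec.~1.2]{GIT20}. For
$d=7$ the right-hand side of \eqref{yudin} is $1.83\ldots$

We solve Problem~A for $d=8$ and $d=24$, and Problem~B for $d=7$. As far as we
know, these cases were open. Let $\Lambda_8=\sE_8$, let $\Lambda_{24}$ be the
Leech lattice, and denote their minimal squared lengths by
\[
\rho_8=2,\qquad \rho_{24}=4.
\]

\begin{thm}\label{thm-A}
Let $d\in\{8,24\}$ and $1\le i\le d$. Every lattice $L\subset\R^d$ satisfies
\[
\lambda_i(L)\lambda_{d+1-i}(L^*)\le\rho_d.
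\]
Equality holds if and only if $L$ is similar to $\Lambda_d$.
\end{thm}

\begin{thm}\label{thm-B}
Every lattice $L\subset\R^7$ satisfies
\[
\mu(L)\lambda_1(L^*)\le\frac32.
\]
Equality holds if and only if $L$ is similar to $\sE_7$.
\end{thm}

Theorem~\ref{thm-A} is a special case of a result for arbitrary periodic sets
(Theorem~\ref{thm-P}). This generality is needed for Theorem~\ref{thm-B}, which
is obtained from a periodic set in $\R^8$ that is usually not a lattice.

\begin{rem}
The number $\rho_d$ is the Hermite constant in dimension $d$, by theorems of
Blichfeldt (see \cite{CS99}) and of Cohn and Kumar \cite{CK09}. Together with
Minkowski's second theorem, this bounds by $\rho_d$ the \emph{geometric mean} of
the $d$ products $\lambda_i(L)\lambda_{d+1-i}(L^*)$. Theorem~\ref{thm-A} gives
the same bound for each product separately.
\end{rem}

\begin{rem}
Theorem~\ref{thm-B} has two equivalent forms.

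(1) An ellipsoid $K\subset\R^7$ with no integer points in its interior has
lattice width at most $3$. That is, $\max_{x,x'\in K}\langle w,x-x'\rangle\le3$
for some $w\in\Z^7\setminus\{0\}$. Thus $3$ is the exact constant in the
flatness theorem for seven-dimensional ellipsoids.

(2) The flat torus $\R^7/L$ has diameter $\mu(L)$ and first positive Laplace
eigenvalue $\nu_1=4\pi^2\lambda_1(L^*)^2$. Hence
$\nu_1\operatorname{diam}^2\le9\pi^2$ for all flat seven-dimensional tori, and
$\R^7/\sE_7$ is the only extremal torus up to scaling.
\end{rem}

\subsection{Uncertainty principle with a hyperplane condition}
Sign uncertainty principles were introduced by Bourgain, Clozel, and Kahane
\cite{BCK10}. Put
\[
\widehat f(y)=\int_{\R^d}f(x)e^{-2\pi i\langle x,y\rangle}\,dx,\qquad
r(f)=\sup\{|x|\colon f(x)<0\},
\]
and let
\[
A_d^{\pm}=\inf r(f)\,r(\pm\widehat f\,).
\]
Here $f$ runs over nontrivial even real functions with
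$f,\widehat f\in C(\R^d)\cap L^1(\R^d)$, $\widehat f(0)\le0$, and
$\pm f(0)\le0$. Cohn and Gon\c{c}alves \cite{CG19} showed that
\[
A_8^-=2,\qquad A_{24}^-=4,\qquad A_{12}^+=2.
\]
The first two values rest on the sphere packing functions of
\cite{Vi17,CKMRV17}. The third needed a new function, and Cohn and
Gon\c{c}alves asked why dimension twelve should be exceptional.

In the definition of $A_d^-$, the inequalities $f\ge0$ and $\widehat f\le0$ are
required at the origin. Our main analytic result is that, for $d=8$ and $24$,
they can be required on a whole hyperplane without changing the infimum. Set
\[
\Pi=\{x\in\R^d\colon x_d=0\},\qquad
\Omega_d=\Pi\cup\{x\in\R^d\colon |x|^2\ge\rho_d\},\qquad \Z_+=\{0,1,\dots\}.
\]

\begin{thm}\label{thm-U}
Let $d\in\{8,24\}$. There is an even real Schwartz function $f_d$ on $\R^d$
such that
\[
\widehat{f_d}=-f_d,\qquad f_d\ge0\ \text{ on }\ \Omega_d.
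\]
Its zeros in $\Omega_d$ are exactly the origin and the points with
$|x|^2\in\rho_d+2\Z_+$. In particular,
\[
\min r(f)\,r(-\widehat f\,)=\rho_d
\]
over the functions admissible for $A_d^-$ that satisfy $f\ge0$ and
$\widehat f\le0$ on $\Pi$.
\end{thm}

The function has the form
\begin{equation}\label{def-f}
f_d(x)=a(|x|^2)+\frac{d\,x_d^2-|x|^2}{\rho_d}\,b(|x|^2),
\end{equation}
where $a(|x|^2)$ is a $-1$ eigenfunction of the Fourier transform on $\R^d$ and
$b(|x|^2)$ is a $+1$ eigenfunction on $\R^{d+4}$. For $d=8$, the function $b$ is
the extremizer of Cohn and Gon\c{c}alves. So their twelve-dimensional function
occurs as the second spherical harmonic component of an extremal function for
$\sE_8$.

The radial ingredients of \eqref{def-f} are known. The function $a$ comes from
\cite{Vi17} for $d=8$ and from \cite{CKMRV17} for $d=24$. The eigenfunction in
dimension $28$ is of the kind constructed by Feigenbaum, Grabner, and Hardin
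\cite{FGH21}. Serre derivatives, which link $a$ and $b$ below, are used to study
such families in \cite{FGH21,Le26}. What we add is the combination
\eqref{def-f}, the inequality
\begin{equation}\label{key}
\rho_d\,a(u)\ge u\,b(u),\qquad u\ge0,
\end{equation}
and the geometric consequences. All the proofs can be checked by hand.

\begin{rem}
Formula \eqref{def-f} was suggested by the bandlimited uncertainty principle
\cite[Theorem~1.2]{GIT20}, whose extremizers need not be radial. One of them is
\[
\frac{x_d^2\,|x|^{-d}J_{d/2}^2(|x|)}{1-|x|^2/q_{d/2,1}^2},
\]
which vanishes on $\Pi$. Poisson summation with this function leads to
$\lambda_d(L)\lambda_1(L^*)\le\pi^{-1}q_{d/2,1}$, that is, to $2.41\ldots$ for
$d=8$ and $5.31\ldots$ for $d=24$. The use of a weight $x_d^2$ to detect lattice
vectors off a hyperplane is already present in \cite{Ba93}.
\end{rem}

\subsection{Structure of the paper}
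Section~\ref{sec-aux} collects the facts about modular forms that we use,
together with Viazovska's construction of Fourier eigenfunctions. In
Section~\ref{sec-U} we define $f_d$ and prove Theorem~\ref{thm-U}.
Section~\ref{sec-P} treats periodic sets and gives Theorem~\ref{thm-A}. In
Section~\ref{sec-7} we prove a stronger form of Theorem~\ref{thm-B}, and related
sharp inequalities whose extremizers are $\sA_2$, $\sD_4$, and $\sE_6$.

\section{Notation and auxiliary results}\label{sec-aux}

A lattice is \emph{even} if all its squared lengths are even integers. By
polarization, an even lattice $L$ satisfies $L\subset L^*$. Up to isometry,
$\Lambda_d$ is the only even lattice $L=L^*$ in $\R^d$, $d\in\{8,24\}$, whose
nonzero vectors have squared length at least $\rho_d$. Its vectors of squared
length $\rho_d$ span $\R^d$. For these facts, and for the root lattices used in
Section~\ref{sec-7}, see \cite[Chaps.~4, 12, 16]{CS99}.

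We use the following case of Bochner's identity \cite[Chap.~IV]{SW71}. Let $P$
be a harmonic quadratic form on $\R^d$. If $b(|x|^2)$ is a Schwartz function on
$\R^{d+4}$ with Fourier transform $\widetilde b(|y|^2)$, then on $\R^d$
\begin{equation}\label{bochner}
\bigl(P(x)\,b(|x|^2)\bigr)^{\wedge}(y)=-P(y)\,\widetilde b(|y|^2).
\end{equation}

For $z$ in the upper half-plane $\HH$, write
\[
p=e^{\pi iz},\qquad q=p^2,\qquad D=\frac1{2\pi i}\,\frac d{dz}.
\]
On the imaginary axis $z=it$ we have $d/dt=-2\pi D$. The following formulas are
classical; see, e.g., \cite{Za08}, \cite[Chaps.~21, 22]{WW27}, and
\cite[Sec.~2]{CKMRV22}. Let
\[
U=\Bigl(\sum_{k\in\Z}p^{k^2}\Bigr)^4,\qquad
V=\Bigl(\sum_{k\in\Z}e^{\pi iz(k+1/2)^2}\Bigr)^4,\qquad
W=\Bigl(\sum_{k\in\Z}(-1)^kp^{k^2}\Bigr)^4.
\]
These functions do not vanish on $\HH$. They satisfy $U=V+W$ and
\begin{equation}\label{UVW}
(U,V,W)(z\pm1)=(W,-V,U)(z),\qquad (U,V,W)(-1/z)=-z^2\,(U,W,V)(z).
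\end{equation}
We denote the modular lambda function by
\[
m=V/U=16p-128p^2+O(p^3).
\]
One has $0<m(it)<1$ for $t>0$, and
\begin{equation}\label{m}
m(z\pm1)=\frac{m}{m-1},\qquad m(-1/z)=1-m,\qquad Dm=\tfrac12\,Um(1-m).
\end{equation}
By $\log m$ and $\log(1-m)$ we mean the holomorphic branches on $\HH$ that are
real on the imaginary axis. They are interchanged by $z\mapsto-1/z$, and
\begin{equation}\label{logm}
\log m=4\log2+\pi iz-8p+O(p^2),\qquad \log(1-m)=O(p).
\end{equation}
Hence the shift $z\mapsto z\pm1$ acts by
\begin{equation}\label{log-shift}
\log m\mapsto\log m-\log(1-m)\pm\pi i,\qquad \log(1-m)\mapsto-\log(1-m).
\end{equation}
We also need
\begin{gather}
\Delta=q\prod_{k\ge1}(1-q^k)^{24}=\frac{U^6m^2(1-m)^2}{256},\qquad
E_2=\frac{D\Delta}{\Delta}=1-24\sum_{k\ge1}\frac{kq^k}{1-q^k},\label{Delta}\\
H=\frac{256(1-m)}{m^2}=q^{-1}\prod_{k\ge1}(1-q^{2k-1})^{24},\label{H}\\
\Theta=\frac{U+W}2=\frac{U(2-m)}2=1+24q+\cdots.\notag
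\end{gather}
The last function is a power series in $q$ with nonnegative coefficients.
Therefore, on the imaginary axis,
\begin{equation}\label{E2-Theta}
E_2<1<1+24q\le\Theta.
\end{equation}
Logarithmic differentiation of \eqref{Delta}, combined with \eqref{m}, gives
\begin{equation}\label{DU}
\frac{DU}{U}=\frac{E_2-U(1-2m)}6.
\end{equation}

Let $n$ be a positive multiple of $4$. For $\phi$ holomorphic on $\HH$, put
\[
\phi^\sharp(z)=z^{n/2-2}\phi(-1/z),
\]
so that $\phi^{\sharp\sharp}=\phi$. We write $\phi\in\mathcal M_n$ if
\begin{equation}\label{class}
\phi(z+1)-2\phi(z)+\phi(z-1)=-2\phi^\sharp(z),\qquad
\phi^\sharp(z)=\sum_{k\ge0}c_kp^{2k+1}
\end{equation}
with some coefficients $c_k$. The second condition means that
$\phi^\sharp(z+1)=-\phi^\sharp(z)$ and that $\phi^\sharp$ is bounded as
$\operatorname{Im}z\to\infty$.

The next lemma is Viazovska's construction \cite{Vi17}; see also
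\cite{CG19,FGH21}. We give the proof in the form we need.

\begin{lem}\label{lem-V}
Let $\phi\in\mathcal M_n$ and $\rho>0$. Suppose that
$\phi(z)=O(e^{\pi\rho\operatorname{Im}z})$ for $|\operatorname{Re}z|\le1$,
$\operatorname{Im}z\ge1$. Then
\begin{equation}\label{g-phi}
g_\phi(u)=4\sin^2\frac{\pi u}2\int_0^\infty\phi(it)e^{-\pi ut}\,dt,\qquad u>\rho,
\end{equation}
extends holomorphically to $\operatorname{Re}u>-1$. The function
$g_\phi(|x|^2)$ is a Schwartz function on $\R^n$ and a Fourier eigenfunction
with eigenvalue $-(-1)^{n/4}$.
\end{lem}

\begin{proof}
We have $\phi(z)=z^{n/2-2}\phi^\sharp(-1/z)$. Thus $\phi(z)=O(e^{-c/|z|})$ for
some $c>0$ as $z\to0$ in the sector $|\operatorname{Re}z|\le\operatorname{Im}z$.
Put $e_z=e^{\pi izu}$. Since $-4\sin^2(\pi u/2)=e^{\pi iu}-2+e^{-\pi iu}$, for
$u>\rho$ we have
\[
-ig_\phi(u)=\int_1^{1+i\infty}\phi(z-1)e_z\,dz
+\int_{-1}^{-1+i\infty}\phi(z+1)e_z\,dz-2\int_0^{i\infty}\phi(z)e_z\,dz.
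\]
Move the first two contours so that they follow the unit circle to $i$ and then
the imaginary axis. By \eqref{class},
\begin{equation}\label{contour}
\begin{split}
-ig_\phi(u)={}&\int_1^i\phi(z-1)e_z\,dz+\int_{-1}^i\phi(z+1)e_z\,dz\\
&-2\int_0^i\phi(z)e_z\,dz-2\int_i^{i\infty}\phi^\sharp(z)e_z\,dz.
\end{split}
\end{equation}
Call the four terms $I_1,\dots,I_4$. In the first three, the path is bounded and
the factor in front of $e_z$ is $O(e^{-c'/\operatorname{Im}z})$ with $c'>0$. So
these terms are entire in $u$, and they and all their derivatives decay faster
than any power as $u\to+\infty$. Since $\phi^\sharp(it)=O(e^{-\pi t})$, the term
$I_4$ is holomorphic for $\operatorname{Re}u>-1$ and has the same decay. This
proves the continuation and the Schwartz property.

Now let $u=|x|^2$, $x\in\R^n$, and $\varepsilon=(-1)^{n/4}$. The Fourier
transform of $e_z$ is $\varepsilon z^{-n/2}e_{-1/z}$, and the bounds above allow
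us to transform under the integral signs. After the substitution $w=-1/z$, we
find that $\widehat{I_3}=-\varepsilon I_4$ and
\[
\widehat{I_1}=\varepsilon\int_{-1}^iw^{n/2-2}\phi\Bigl(-\frac{w+1}w\Bigr)e_w\,dw.
\]
Since $\phi^\sharp$ changes sign under translation by $1$,
\begin{align*}
w^{n/2-2}\phi\Bigl(-\frac{w+1}w\Bigr)
&=(w+1)^{n/2-2}\phi^\sharp\Bigl(\frac w{w+1}\Bigr)\\
&=-(w+1)^{n/2-2}\phi^\sharp\Bigl(-\frac1{w+1}\Bigr)=-\phi(w+1).
\end{align*}
Thus $\widehat{I_1}=-\varepsilon I_2$. Fourier inversion gives
$\widehat{I_2}=-\varepsilon I_1$ and $\widehat{I_4}=-\varepsilon I_3$.
\end{proof}

\begin{lem}\label{lem-S}
If $\phi\in\mathcal M_{n+4}$, then $D\phi+\frac n{24}E_2\phi\in\mathcal M_n$.
\end{lem}

\begin{proof}
The operator $D+\frac n{24}E_2$ is the Serre derivative in weight $-n/2$. It
intertwines the actions of $\mathrm{SL}_2(\Z)$ in weights $-n/2$ and $2-n/2$;
see \cite[Sec.~5.1]{Za08}. Hence it commutes with integer shifts and carries the
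operation $\sharp$ for $n+4$ into the operation $\sharp$ for $n$. It also
preserves the class of odd power series in $p$.
\end{proof}

\section{Extremal functions in dimensions 8 and 24}\label{sec-U}

Throughout this section $d\in\{8,24\}$ and $\rho=\rho_d$. We define two
functions $\varphi$ and $\psi$ on $\HH$. For $d=8$, let
\begin{equation}\label{forms8}
\varphi=256\Bigl(\frac1{V^2}-\frac1{U^2}\Bigr)=\frac{256(1-m^2)}{U^2m^2},\qquad
\psi=\frac{128(1-m)(2+m+2m^2)}{Um^2}.
\end{equation}
For $d=24$, let $\varphi=R/\Delta$ and $\psi=S/\Delta$, where
\begin{equation}\label{forms24}
\begin{gathered}
R=256\Bigl(\frac{1-m}{m^2}+2\log m+m(1-m)\Bigr),\\
S=\frac{128\,U(1-m)^3(2+3m+2m^2)}{m^2}.
\end{gathered}
\end{equation}
In both dimensions $\varphi$ and $\psi$ are real on the imaginary axis, and
\begin{equation}\label{growth}
\varphi(z)\sim\psi(z)\sim p^{-\rho},\qquad
\operatorname{Im}z\to\infty,\quad|\operatorname{Re}z|\le1.
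\end{equation}

\begin{thm}\label{thm-ab}
\textup{(i)} We have $\psi\in\mathcal M_d$ and $\varphi\in\mathcal M_{d+4}$. The
functions $a=g_\psi$ and $b=g_\varphi$ of Lemma~\ref{lem-V} vanish on
$\rho+2\Z_+$.

\smallbreak
\textup{(ii)} We have $b(u)\ge0$ for $u\ge\rho$.

\smallbreak
\textup{(iii)} The function
\[
h(u)=a(u)-\frac u\rho\,b(u)
\]
is strictly positive on $(0,\infty)\setminus(\rho+2\Z_+)$. In particular,
\eqref{key} holds.
\end{thm}

\begin{proof}
We first check the transformation laws. Then we write $h$ as a Laplace transform
and study the sign of its kernel.

\subsection*{Transformation laws}
Let $d=8$. By \eqref{UVW}, with $n=12$,
\[
\varphi^\sharp=256(W^{-2}-U^{-2}),\qquad
\varphi(z\pm1)=256(V^{-2}-W^{-2})=\varphi-\varphi^\sharp.
\]
The function $\varphi^\sharp$ changes sign under $z\mapsto z+1$ and is $O(p)$.
Hence $\varphi\in\mathcal M_{12}$. Formulas \eqref{m} and \eqref{DU} give
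\begin{equation}\label{serre8}
D\varphi+\tfrac13E_2\varphi
=\frac{256(1-m)}{3Um^2}\bigl((1-2m)(1+m)-3\bigr)=-\tfrac23\,\psi.
\end{equation}

Let $d=24$. Since $\Delta$ is modular of weight $12$, for $n=28$ we have
$\varphi^\sharp(z)=R(-1/z)/\Delta(z)$. By \eqref{m},
\[
R(-1/z)=256\Bigl(\frac m{(1-m)^2}+2\log(1-m)+m(1-m)\Bigr).
\]
The terms of orders $m$ and $m^2$ cancel. So this expression is $O(p^3)$, and
$\varphi^\sharp=O(p)$. The shift $z\mapsto z\pm1$ fixes $(1-m)/m^2$, and it
interchanges $m(1-m)$ and $-m/(1-m)^2$. Together with \eqref{log-shift}, this
shows that $R(-1/z)$ changes sign under the shift and that
\[
R(z\pm1)=R(z)-R(-1/z)\pm512\pi i.
\]
Adding these two identities, we get $\varphi\in\mathcal M_{28}$. Next,
\begin{equation}\label{dR}
\frac{dR}{dm}=-256\,\frac{2-m-2m^2-m^3+2m^4}{m^3}
=-256\,\frac{(1-m)^2(2+3m+2m^2)}{m^3}.
\end{equation}
By \eqref{m} and \eqref{Delta} it follows that
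\begin{equation}\label{serre24}
DR=-S,\qquad D\varphi+E_2\varphi=-\psi.
\end{equation}

In both cases Lemma~\ref{lem-S} gives $\psi\in\mathcal M_d$. By \eqref{growth},
Lemma~\ref{lem-V} applies to $\psi$ and $\varphi$, and the integral in
\eqref{g-phi} is $O((u-\rho)^{-1})$ as $u\to\rho+$. The factor $\sin^2(\pi u/2)$
therefore makes $a$ and $b$ vanish at $\rho,\rho+2,\dots$ This proves~(i).

\subsection*{An integral formula for $h$}
Since $\varphi(it)\to0$ as $t\to0+$, integration by parts gives
\[
u\int_0^\infty\varphi(it)e^{-\pi ut}\,dt
=-2\int_0^\infty(D\varphi)(it)e^{-\pi ut}\,dt,\qquad u>\rho.
\]
Set
\[
\chi=\psi-E_2\varphi,\qquad \kappa_8=\tfrac13,\qquad \kappa_{24}=\tfrac12.
\]
By \eqref{serre8} and \eqref{serre24}, we have
$\psi+\frac2\rho D\varphi=\kappa_d\chi$. Hence
\begin{equation}\label{h-int}
h(u)=4\kappa_d\sin^2\frac{\pi u}2\int_0^\infty\chi(it)e^{-\pi ut}\,dt,\qquad u>\rho.
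\end{equation}

\subsection*{Positivity of the kernels}
From now on, all modular expressions are evaluated at $z=it$, $t>0$. We claim
that
\begin{equation}\label{kernels}
\varphi>0,\qquad\psi>\Theta\varphi.
\end{equation}
For $d=8$ the first inequality is clear from \eqref{forms8}, and
\begin{equation}\label{diff8}
\psi-\Theta\varphi=\frac{128(1-m)}{Um^2}\bigl(2+m+2m^2-(2-m)(1+m)\bigr)
=\frac{384(1-m)}U>0.
\end{equation}

Let $d=24$. As a function of $m\in(0,1]$, $R$ vanishes at $m=1$ and decreases by
\eqref{dR}. Thus $R>0$. Dividing $S$ by $\Theta=U(2-m)/2$, we obtain
\begin{equation}\label{S-Theta}
\frac S\Theta=H-256+256\,m^2\,\frac{3-2m}{2-m}.
\end{equation}
With $s=1-m\in(0,1)$, this gives
\begin{align*}
\frac1{256}\Bigl(\frac S\Theta-R\Bigr)
&=-1+\frac{1-3s^2+2s^3}{1+s}-s(1-s)-2\log(1-s)\\
&=\frac{4s^3}{1+s}+\bigl(-2\log(1-s)-2s-s^2\bigr)
=\frac{4s^3}{1+s}+2\sum_{k\ge3}\frac{s^k}k>0.
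\end{align*}
So \eqref{kernels} holds in both dimensions.

The first inequality in \eqref{kernels} proves~(ii). By \eqref{kernels} and
\eqref{E2-Theta},
\begin{equation}\label{chi-pos}
\chi=(\psi-\Theta\varphi)+(\Theta-E_2)\varphi>0.
\end{equation}

\subsection*{Proof of (iii) for $d=8$}
As $t\to\infty$, we have $\Theta-E_2=O(q)$ and $\varphi=O(q^{-1})$. So
\eqref{diff8} and \eqref{chi-pos} show that $\chi$ stays bounded. By analytic
continuation, \eqref{h-int} holds for all $u>0$. Now (iii) follows from
\eqref{chi-pos}.

\subsection*{Proof of (iii) for $d=24$}
Here the integral in \eqref{h-int} diverges for $u\le2$, and we subtract the
leading term of $\chi$. Put
\[
R_0=q^{-1}-24+2048\log2-512\pi t.
\]
The terms of order $p$ in $512\log m$ and in $256m(1-m)$ cancel. Hence
\eqref{logm}, \eqref{H}, and \eqref{S-Theta} give
\begin{equation}\label{RS-asymp}
R=R_0+O(q),\qquad S=q^{-1}-256+O(q),\qquad t\to\infty.
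\end{equation}
Let
\[
\ell(t)=512\pi t-\beta,\qquad\beta=208+2048\log2.
\]
Then $S-E_2R=\ell(t)+O(tq)$, and so $\chi=\ell(t)e^{2\pi t}+O(t)$.

Consequently, \eqref{h-int} holds for all $u>2$. By \eqref{chi-pos}, this proves
(iii) in that range. For all $u>0$, analytic continuation gives
\begin{equation}\label{h-cont}
h(u)=2\sin^2\frac{\pi u}2\biggl(\frac{512}{\pi(2-u)^2}+\frac\beta{\pi(2-u)}
+\int_0^\infty\bigl(\chi(it)-\ell(t)e^{2\pi t}\bigr)e^{-\pi ut}\,dt\biggr),
\end{equation}
where the singularity at $u=2$ is removable and $h(2)=256\pi>0$. For $0<u<2$ the
first two terms in the bracket are positive. It remains to prove that
\begin{equation}\label{chi-ell}
q\chi>\ell(t),\qquad t>0.
\end{equation}

For $t\le1$ this follows from \eqref{chi-pos}, because
$\beta>1620>512\pi$ and hence $\ell(t)<0$.

Let $t\ge1$, so that $p<1/20$ and $q<1/400$. Then
\[
U<\Bigl(1+\frac{2p}{1-p}\Bigr)^4<2,\qquad V>16p,
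\]
whence $m>8p$ and $256m^2>16384q$. By \eqref{H},
\[
H\ge q^{-1}\Bigl(1-24\sum_{k\ge1}q^{2k-1}\Bigr)
=q^{-1}-\frac{24}{1-q^2}>q^{-1}-24-q.
\]
Since $3-2m>2-m$, formula \eqref{S-Theta} yields
$S/\Theta>q^{-1}-280+16000q>0$. Multiplying by $\Theta\ge1+24q$ and noting that
$24\cdot280=6720$, we get
\begin{equation}\label{S-low}
S>q^{-1}-256+9000q.
\end{equation}
This has two consequences. First, as $24\cdot256<9000$,
\[
(1+24q)S>q^{-1}-232.
\]
Second, by \eqref{serre24},
\[
\frac d{dt}(R-R_0)=2\pi(S-q^{-1}+256)>0,\qquad t\ge1.
\]
Since $R-R_0\to0$ as $t\to\infty$, it follows that $R<R_0$ for $t\ge1$.

Finally, the series $1/\Delta=q^{-1}+24+\cdots$ has positive coefficients. Hence
\[
\frac1\Delta>q^{-1}+24,\qquad\frac{E_2}\Delta=-D\Bigl(\frac1\Delta\Bigr)<q^{-1}.
\]
As $R$ and $S$ are positive, we conclude that
\[
q\chi=\frac q\Delta\,S-\frac{qE_2}\Delta\,R>(1+24q)S-R>q^{-1}-232-R_0=\ell(t).
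\]
This proves \eqref{chi-ell} and the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-U}]
Define $f_d$ by \eqref{def-f}, with $a$ and $b$ from Theorem~\ref{thm-ab}. It is
an even real Schwartz function. By Lemma~\ref{lem-V}, $a(|x|^2)$ has eigenvalue
$-1$ on $\R^d$, and $b(|x|^2)$ has eigenvalue $+1$ on $\R^{d+4}$. The polynomial
$d\,x_d^2-|x|^2$ is harmonic, so \eqref{bochner} gives $\widehat{f_d}=-f_d$.

We can write
\[
f_d(x)=h(|x|^2)+\frac d\rho\,x_d^2\,b(|x|^2).
\]
The second term vanishes on $\Pi$ and is nonnegative for $|x|^2\ge\rho$. The
first is positive if $x\ne0$ and $|x|^2\notin\rho+2\Z_+$. Both vanish when
$|x|^2\in\rho+2\Z_+$. In particular, $f_d$ vanishes at every nonzero vector of
$\Lambda_d$, and Poisson summation over $\Lambda_d=\Lambda_d^*$ gives
$f_d(0)=-f_d(0)$. Thus $f_d(0)=0$, and the assertions on signs and zeros follow.

The last assertion follows from $r(f_d)\,r(-\widehat{f_d})\le\rho_d$ and the
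equality $A_d^-=\rho_d$ of \cite{CG19}.
\end{proof}

\section{Transference for periodic sets}\label{sec-P}

A \emph{periodic set} is a nonempty union $X=\bigcup_{j=1}^N(\Gamma+y_j)$ of
distinct cosets of a lattice $\Gamma\subset\R^d$. Its \emph{spectrum} $X^*$ is
the support of the Fourier transform of $\sum_{x\in X}\delta_x$. Explicitly,
\[
X^*=\{w\in\Gamma^*\colon\sigma(w)\ne0\},\qquad
\sigma(w)=\sum_{j=1}^Ne^{2\pi i\langle w,y_j\rangle}.
\]
We define the successive minima of the discrete sets $X-X$ and $X^*$ as for
lattices, with the value $\infty$ if there are too few independent vectors. If
$X$ is a lattice, then $X-X=X$ and $X^*$ is the dual lattice. So part~(ii) of
the next result contains Theorem~\ref{thm-A}.

\begin{thm}\label{thm-P}
Let $d\in\{8,24\}$ and let $X\subset\R^d$ be a periodic set.

\smallbreak
\textup{(i)} If the vectors $x\in(X-X)\cup X^*$ with $|x|^2<\rho_d$ do not span
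$\R^d$, then $X$ is a translate of a lattice isometric to $\Lambda_d$.

\smallbreak
\textup{(ii)} For every $i=1,\dots,d$,
\[
\lambda_i(X-X)\,\lambda_{d+1-i}(X^*)\le\rho_d.
\]
Equality holds if and only if $X$ is a translate of a lattice similar to
$\Lambda_d$.
\end{thm}

\begin{rem}
The weaker bound $\lambda_1(X-X)\lambda_1(X^*)\le\rho_d$ follows from the sphere
packing theorems \cite{Vi17,CKMRV17} and the theorem of Cohen, Cohn, and
Viazovska on stealthy configurations \cite{CCV26}. The passage from even squared
distances to an even lattice in the proof below is taken from
\cite[Sec.~8]{CE03}.
\end{rem}

\begin{proof}
Part~(i). After a translation and a rotation we may assume that $0\in X$ and
that all the short vectors in question lie in $\Pi$. Then
$(X-X)\cup X^*\subset\Omega_d$. Since $\widehat{f_d}=-f_d$, Poisson summation
gives
\[
\sum_{j,k=1}^N\,\sum_{v\in\Gamma}f_d(v+y_j-y_k)
+\frac1{\operatorname{vol}(\R^d/\Gamma)}\sum_{w\in X^*}|\sigma(w)|^2f_d(w)=0.
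\]
By Theorem~\ref{thm-U} every term is nonnegative, so every term is zero. Hence
\begin{equation}\label{norms}
|x|^2\in\rho_d+2\Z_+\quad\text{for all nonzero }x\in(X-X)\cup X^*.
\end{equation}

Let $M$ be the group generated by $X$. By \eqref{norms} and polarization, the
vectors of $X$ have even squared lengths and integer inner products. The same is
then true of $M$. As $\Gamma\subset M\subset\Gamma^*$, the group $M$ is an even
lattice.

The function $\sigma$ is $M^*$-periodic and $\sigma(0)=N$. Therefore
$M^*\subset X^*$ and $X^*+M^*=X^*$. By \eqref{norms}, $M^*$ is also even, and
its nonzero vectors have squared length at least $\rho_d$. So
$M\subset M^*\subset M^{**}=M$, and $M$ is isometric to $\Lambda_d$.

If $w\in X^*$ and $v\in M=M^*$, then $w$, $v$, and $w+v$ all lie in $X^*$. Thus
\[
2\langle w,v\rangle=|w+v|^2-|w|^2-|v|^2\in2\Z,
\]
which shows that $X^*\subset M^*$. The Fourier transform of
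$\sum_{x\in X}\delta_x$ is therefore a measure supported on $M^*$. Hence $X$ is
invariant under translations by $M$, and $X=M$.

\smallbreak
Part~(ii). Suppose that the product is at least $\rho_d$. Since
$(cX)^*=c^{-1}X^*$ for $c>0$, we may dilate $X$ so that both factors are at
least $\sqrt{\rho_d}$. The vectors of $X-X$ of length less than $\sqrt{\rho_d}$
then span a space of dimension at most $i-1$. Those of $X^*$ span a space of
dimension at most $d-i$. Together they span at most $d-1$ dimensions, so by (i)
$X$ is a translate of a copy of $\Lambda_d$.

All successive minima of $\Lambda_d=\Lambda_d^*$ equal $\sqrt{\rho_d}$. So the
product is exactly $\rho_d$ in this case. This proves both the inequality and
the statement on equality.
\end{proof}

\section{The covering radius in dimension 7 and other root lattices}\label{sec-7}

We now apply Theorem~\ref{thm-P}~(i) to sets in $\R^8$ made of layers of lower
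dimension. The layers are arranged as in the classical gluing constructions of
$\sE_8$ \cite[Chap.~4]{CS99}; for linear programming bounds on fibered packings,
see \cite{Sa26}. The point of Theorem~\ref{thm-P}~(i) is that it needs no
information about the vectors parallel to the layers.

Recall that $\sE_7$ is the orthogonal complement in $\sE_8$ of any vector of
squared length $2$. It has index $2$ in $\sE_7^*$, and the least squared length
in $\sE_7^*\setminus\sE_7$ is $3/2$.

\begin{thm}\label{thm-7}
Let $L\subset\R^7$ be a lattice and $y\in\R^7\setminus L$. Then
\begin{equation}\label{ineq7}
\operatorname{dist}(y,L)\cdot
\min\{|w|\colon w\in L^*,\ \langle w,y\rangle\notin\Z\}\le\frac32.
\end{equation}
Equality holds if and only if, after a similarity fixing the origin, $L=\sE_7$
and $y\in\sE_7^*\setminus\sE_7$.
\end{thm}

\begin{proof}
Suppose that the product is at least $3/2$. Dilate so that both factors are at
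least $\sqrt{3/2}$. In $\R^8=\R^7\times\R$ consider
\[
\Gamma=L\times\sqrt2\,\Z,\qquad X=\Gamma\cup\bigl(\Gamma+(y,1/\sqrt2)\bigr).
\]
Then
\[
X-X=\Gamma\cup\bigl(\Gamma\pm(y,1/\sqrt2)\bigr)
\]
and
\[
X^*=\bigl\{(w,l/\sqrt2)\colon w\in L^*,\ l\in\Z,\
1+(-1)^le^{2\pi i\langle w,y\rangle}\ne0\bigr\}.
\]
Every vector $x$ of these two sets has the form $(x',l/\sqrt2)$ with $l\in\Z$.
If $|l|\ge2$, then $|x|^2\ge2$. If $|l|=1$, then either $x'\in L\pm y$, or
$x'\in L^*$ and $\langle x',y\rangle\notin\Z$. In both cases
$|x|^2\ge\frac32+\frac12=2$. So all vectors with $|x|^2<2$ lie in the hyperplane
$l=0$.

By Theorem~\ref{thm-P}~(i), and since $0\in X$, the set $X$ is a lattice
isometric to $\sE_8$. It contains $(0,\sqrt2)$, and the orthogonal complement of
this vector in $X$ is $L\times\{0\}$. Thus $L$ is isometric to $\sE_7$. Inner
products in $X$ are integers, so $y\in L^*$.

Conversely, let $L=\sE_7$ and $y\in\sE_7^*\setminus\sE_7$. A vector
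$w\in\sE_7^*$ satisfies $\langle w,y\rangle\notin\Z$ exactly when
$w\notin\sE_7$. So both factors in \eqref{ineq7} equal $\sqrt{3/2}$. Hence the
product never exceeds $3/2$, and it equals $3/2$ precisely in the stated case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-B}]
Choose $y$ with $\operatorname{dist}(y,L)=\mu(L)$. The second factor in
\eqref{ineq7} is at least $\lambda_1(L^*)$. Hence $\mu(L)\lambda_1(L^*)\le3/2$,
and equality forces $L$ to be similar to $\sE_7$. For $\sE_7$ equality does
hold, since $\mu(\sE_7)\ge\sqrt{3/2}=\lambda_1(\sE_7^*)$.
\end{proof}

The same method gives sharp transference inequalities for sublattices of small
index.

\begin{thm}\label{thm-index}
Let $(n,G,Q)$ be one of the triples
\[
(2,\ \Z/3\Z,\ \sA_2),\qquad(4,\ (\Z/2\Z)^2,\ \sD_4),\qquad(6,\ \Z/3\Z,\ \sE_6).
\]
If $L\subset M$ are lattices in $\R^n$ with $M/L\cong G$, then
\[
\min_{v\in M\setminus L}|v|\cdot\min_{w\in L^*\setminus M^*}|w|\le\frac{n+2}6.
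\]
Equality holds if and only if the pair $(L,M)$ is similar to $(Q,Q^*)$.
\end{thm}

\begin{proof}
Put $\tau=(n+2)/6$. Let $K\subset\R^{8-n}$ be $\sE_6$, $\sD_4$, or $\sA_2$ for
$n=2$, $4$, or $6$, respectively. Then $K^*/K\cong Q^*/Q\cong G$. The least
squared lengths in $K\setminus\{0\}$, $K^*\setminus K$, and $Q^*\setminus Q$ are
$2$, $2-\tau$, and $\tau$. The orthogonal complement of any copy of $K$ in
$\sE_8$ is isometric to $Q$.

Suppose that the product is at least $\tau$, and dilate so that both factors are
at least $\sqrt\tau$. Fix an isomorphism $\iota\colon M/L\to K^*/K$ and form the
lattice
\[
X=\{(v,k)\in M\times K^*\colon\iota(v+L)=k+K\}\subset\R^8.
\]
It contains $L\times K$, so $X^*\subset L^*\times K^*$. If $(v,k)\in X$ and
$k\notin K$, then $v\notin L$. If $(w,k)\in X^*$ and $w\in M^*$, then $k$ has
integer inner product with every vector of $K^*$, so $k\in K$. Thus a vector of
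$X\cup X^*$ with second component $k\notin K$ has squared length at least
$\tau+(2-\tau)=2$. The same bound is clear if $k\in K\setminus\{0\}$.

By Theorem~\ref{thm-P}~(i), $X$ is isometric to $\sE_8$. The lattice
$L\times\{0\}$ is the orthogonal complement of $\{0\}\times K$ in $X$, so $L$ is
isometric to $Q$. Inner products in $X$ are integers, which gives
$M\subset L^*$. Comparing indices, we get $M=L^*$. For the pair $(Q,Q^*)$ both
factors equal $\sqrt\tau$, and the theorem follows.
\end{proof}

\end{document}
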